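# Ricci minimal volume and optimal metrics on the standard simply connected four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every connected sum $j\mathbb{CP}_2\#k\overline{\mathbb{CP}}_2$ or $mK3\#n(S^2\times S^2)$, we compute the infimum of the volumes of metrics with Ricci curvature between $-1$ and $1$. It equals $2\pi^2\max\{0,3|\tau|-2\chi\}$. This determines the infima of the $L^2$ norms of the Riemann and Ricci tensors, and shows exactly which of these manifolds carry non-Einstein optimal metrics. In particular, LeBrun's non-existence theorem for optimal metrics extends from $k\ge 9j$ to $k\ge 5j+4$. We also prove a stable version for every finitely presented fundamental group.

## 1. Introduction

Unless stated otherwise, four-manifolds are smooth, closed, connected and oriented. We write $\mathcal R,r,\mathring r,s,W_\pm$ for the Riemann, Ricci, trace-free Ricci, scalar and Weyl curvatures, with norms as in [L1]. We write $\|r\|$ for the maximum over $M$ of the absolute values of the Ricci eigenvalues. Put

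$$\mathcal I_{\mathcal R}(M)=\inf_g\int|\mathcal R|^2d\mu,\qquad \mathcal I_r(M)=\inf_g\int|r|^2d\mu,\qquad \mathrm{Vol}_{|r|}(M)=\inf_{\|r_g\|\le1}\mathrm{vol}(g).$$

A metric is *optimal* if it attains $\mathcal I_{\mathcal R}(M)$. Einstein metrics are optimal, and so are scalar-flat anti-self-dual (SFASD) metrics.

Call a four-manifold *standard* if, up to orientation, it is one of

$$M_{j,k}=j\mathbb{CP}_2\#k\overline{\mathbb{CP}}_2,\qquad K_{m,n}=mK3\#n(S^2\times S^2).$$

By Freedman and Donaldson, these represent all homeomorphism types of simply connected smooth four-manifolds, apart from possible counterexamples to the $11/8$ conjecture. Define the *Hitchin–Thorpe defect*

$$\delta(M)=\max\{0,\,3|\tau(M)|-2\chi(M)\}.$$

Thus $\delta(M_{j,k})=\max\{0,k-5j-4\}$ for $k\ge j$, and $\delta(K_{m,n})=\max\{0,4(m-n-1)\}$.

### Previous results

The best results known to me are the following. Take $k\ge j$.

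* **SFASD metrics.** A simply connected SFASD manifold is homeomorphic to $M_{0,k}$ with $k\ge5$, or diffeomorphic to $M_{1,k}$ with $k\ge10$, or diffeomorphic to $K3$ [L1, Prop. 3.5]. All these standard manifolds do carry SFASD metrics. This is due to Yau, Kim–LeBrun–Pontecorvo [KLP], LeBrun [L1], Rollin–Singer [RS] and LeBrun–Maskit [LM]; see [LM, Thm. A].
* **Non-existence.** LeBrun [L1] computed $\mathcal I_{\mathcal R}$ and proved that there is no optimal metric on $M_{0,4}$, on $M_{1,9}$, and on $M_{j,k}$ for $j\ge2$, $k\ge9j$. His argument also covers $mK3$ for $m\ge2$, and gives $\mathcal I_r$ in all these cases.
* **Einstein metrics.** Besides $K3$ and the del Pezzo surfaces, the manifolds $K_{0,n}$ and $M_{j,k}$ with $k\le2j+1$ are now known to be Einstein. This general statement is due to Li–Sun [LS]; see also Ozuch [Oz], Broder–Lafuente [BL] and Chu–Stern [CS]. For these manifolds $\mathcal I_{\mathcal R}=8\pi^2\chi$.
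* **Collapse.** Relatively minimal elliptic surfaces, such as $K3$ and $M_{1,9}$, have $\mathrm{Vol}_{|r|}=0$ [L2].

These results leave $\mathcal I_{\mathcal R}$ undetermined on $M_{j,k}$ for $j\ge2$ and $2j+2\le k<9j$, and on $K_{m,n}$ for $m,n\ge1$.

### New results

**Theorem A.** *Every standard four-manifold $M$ satisfies*

$$\mathrm{Vol}_{|r|}(M)=2\pi^2\delta(M),\qquad \mathcal I_r(M)=8\pi^2\delta(M),\qquad \mathcal I_{\mathcal R}(M)=8\pi^2\big(\chi(M)+\delta(M)\big).\tag{1}$$

*In particular, $M$ has metrics with bounded Ricci curvature and arbitrarily small volume if and only if it satisfies the Hitchin–Thorpe inequality $2\chi\ge3|\tau|$.*

**Theorem B.** *Let $M$ be standard, oriented so that $\tau\le0$.*

1. *If $2\chi+3\tau\le0$, then $M$ has an optimal metric if and only if it is $M_{0,k}$ with $k\ge5$, or $M_{1,k}$ with $k\ge10$, or $K3$. In particular, there is no optimal metric on*
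$$M_{j,k}\quad(j\ge2,\ k\ge5j+4)\qquad\text{or}\qquad K_{m,n}\quad(m\ge2,\ n\le m-1).$$
2. *If $2\chi+3\tau>0$, then every optimal metric on $M$ is Einstein.*

So, up to orientation, the only standard manifolds with non-Einstein optimal metrics are $M_{0,k}$ with $k\ge5$ and $M_{1,k}$ with $k\ge10$. LeBrun asked whether there are optimal metrics that are not Bach-flat [L1, §11]. The proof of Theorem B shows that there are none on standard manifolds.

The range $k\ge5j+4$ is exactly the range in which the Hitchin–Thorpe theorem excludes Einstein metrics on $M_{j,k}$ with $k\ge j$. We do not decide the existence of optimal metrics in the remaining cases. Part 2 shows that this is the same problem as the existence of Einstein metrics.

Call $N$ *inessential* if its fundamental class maps to zero in $H_4(\pi_1N;\mathbb Z)$. Every finitely presented group is the fundamental group of an inessential four-manifold (see §7).

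**Theorem C.** *If $N$ is inessential, there is an $n_0$ such that $M=N\#M_{j,k}$ satisfies (1) for all $j,k\ge n_0$. Such an $M$ has no optimal metric if $2\chi\le3|\tau|$. Otherwise every optimal metric on it is Einstein.*

Neither hypothesis can simply be dropped. Surfaces of general type have $\mathcal I_r>0$ even when $\delta=0$ [L3]. If $N$ has positive simplicial volume, then $\mathrm{Vol}_{|r|}(N\#M_{j,k})>0$ for all $j,k$ [Gr].

### Method

A connected sum lowers $2\chi+3\tau$ by $4$, which accounts for the slope $9$ in [L1]. We instead glue along short circles, an operation under which $\chi$ and $\tau$ are additive. We then construct enough building blocks with exactly the right volume.

Several ingredients have precedents.

* Gravitational instantons were inserted into collapsing circle bundles by Anderson [An] and Foscolo [Fo].
* Flat sphere bundles over hyperbolic orbifolds appear in [KLP, RS].
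* Desingularized sums of the orbifolds $S^4/\mathbb Z_q$ appear in [L1, LM]. Here we must desingularize using only Ricci-flat spaces.
* The change of collapsing direction in §7 is that of Cheeger–Gromov [CG].

## 2. The lower bound

**Lemma 1.** *Every four-manifold satisfies*

$$8\pi^2\delta\ \le\ \mathcal I_{\mathcal R}-8\pi^2\chi\ \le\ \mathcal I_r\ \le\ 4\,\mathrm{Vol}_{|r|}.$$

*Hence $\mathrm{Vol}_{|r|}\le2\pi^2\delta$ implies (1). Suppose (1) holds and $\tau\le0$. Then every optimal metric is Einstein if $2\chi+3\tau\ge0$, and is SFASD if $2\chi+3\tau\le0$.*

*Proof.* Orient $M$ so that $\tau\le0$. The Gauss–Bonnet and signature formulas give [L1, §3]

$$\int|\mathcal R|^2d\mu-8\pi^2\chi=\int|\mathring r|^2d\mu=-8\pi^2(2\chi+3\tau)+\int\Big(\frac{s^2}{12}+4|W_+|^2\Big)d\mu .$$

This proves the first inequality and the statements about optimal metrics. The other inequalities follow from $|\mathring r|^2\le|r|^2\le4\|r\|^2$. ∎

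## 3. Two gluing operations

### 3.1. Desingularization

Our orbifolds have only isolated singularities. Ignoring orientation, each is modelled on $\mathbb C^2/\mathbb Z_q$, where $q\in\{2,4\}$ and the action is by scalars. We use three Ricci-flat asymptotically locally Euclidean (ALE) spaces, and denote their compact cores by the same letters.

* $A_1$ is the Eguchi–Hanson space $T^*S^2$ [EH], with $q=2$.
* $A_3$ is the Gibbons–Hawking space [GH] given by the linear plumbing $(-2,-2,-2)$. Its group is generated by $\mathrm{diag}(i,-i)$, and is conjugate in $O(4)$ to the scalar group with $q=4$.
* $Q=T^*\mathbb{RP}^2$ is the quotient of the Eguchi–Hanson space $\{z_1^2+z_2^2+z_3^2=1\}\subset\mathbb C^3$ by the free isometry $z\mapsto-z$. It also has $q=4$; see [Su].

A *desingularization* of an orbifold $X$ is a manifold obtained by removing a ball $B^4/\mathbb Z_q$ around each singular point and attaching one of these cores by any diffeomorphism of the boundaries. It inherits an orientation from $X$.

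**Lemma 2.** *Let $(X,h)$ be a compact Riemannian orbifold as above, let $\tilde X$ be a desingularization, and let $\eta>0$. Then $\tilde X$ has a metric $g$ that agrees with $h$ outside arbitrarily small balls about the singular points and satisfies*

$$\|r_g\|\le\|r_h\|+\eta,\qquad \mathrm{vol}(g)\le\mathrm{vol}(h)+\eta .$$

*Proof.* We first flatten $h$ near each singular point. In normal coordinates on a uniformizing chart, $h=e+\alpha$, where $e$ is Euclidean and $|\partial^i\alpha|=O(|x|^{2-i})$ for $i=0,1,2$. Fix a smooth $\beta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For small $\rho>0$ put

$$\psi(x)=\beta\Big(\frac{\log|x|}{\log\rho}\Big),\qquad h'=e+\psi\alpha .$$

Then $h'=h$ for $|x|\ge\rho$ and $h'=e$ for $|x|\le\rho^2$. Also $|x|^i|\partial^i\psi|=O(1/|\log\rho|)$ for $i=1,2$. On $|x|\le\rho$ we therefore have

$$h'-e=O(\rho^2),\qquad \partial h'=O(\rho),\qquad \partial^2h'=\psi\,\partial^2h+O(1/|\log\rho|).$$

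The coordinate formula for the Ricci tensor gives $r_{h'}=\psi r_h+O(1/|\log\rho|)$. Fix $\rho$ so small that $\|r\|$ and the volume increase by less than $\eta/2$.

Every diffeomorphism of a lens space is isotopic to an isometry [Bo]. So $\tilde X$ is obtained by identifying each flat cone isometrically with the cone at infinity of the appropriate ALE space $(E,g_E)$. As $t\to0$, the metrics $t^2g_E$ converge in $C^2$ to $e$ on the fixed annulus $\rho^2/2\le|x|\le\rho^2$. Interpolate there with a fixed cutoff.

The Ricci tensor tends uniformly to zero on the annulus and vanishes in the region it encloses. The enclosed volume tends to that of the flat ball. Taking $t$ small finishes the proof. ∎

Let $\mathbb Z_q$ act on $S^4\subset\mathbb C^2\oplus\mathbb R$ by scalars on $\mathbb C^2$.

**Lemma 3.** *For either orientation of the orbifold, $2\overline{\mathbb{CP}}_2$ is a desingularization of $S^4/\mathbb Z_2$, and $3\overline{\mathbb{CP}}_2$ is a desingularization of $S^4/\mathbb Z_4$.*

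*Proof.* The orbifold $S^4/\mathbb Z_q$ has an orientation-reversing isometry. Removing its two singular balls leaves the product of a lens space and an interval. So it suffices to find decompositions

$$2\overline{\mathbb{CP}}_2=A_1\cup A_1,\qquad 3\overline{\mathbb{CP}}_2=A_3\cup Q.$$

The first is in the proof of [L1, Prop. 9.1]. For the second we use handle calculus [GS].

A diagram of $A_3$ consists of a $(-2)$-framed unknot $C$ and two $(-2)$-framed meridians. Attach a further 2-handle along a third meridian $e$ of $C$, with framing $-1$, and call the result $W$. Blowing down $e$ gives the chain $(-2,-1,-2)$. Two more blow-downs give $(-1,-1)$ and then $(0)$. Hence

$$W\cong(S^2\times D^2)\#3\overline{\mathbb{CP}}_2 .$$

Every diffeomorphism of $S^1\times S^2$ extends over $S^1\times B^3$ [LP]. So capping $W$ with $S^1\times B^3$ in any way gives $3\overline{\mathbb{CP}}_2$.

The complement $Q'$ of $A_3$ in this manifold is $S^1\times B^3$ with a 2-handle attached along the belt circle $\kappa$ of the handle $e$. After $e$ is blown down, $\kappa$ is a meridian of the middle component of $(-2,-1,-2)$. It is thus a regular fibre of the Seifert fibration of $\partial W$ over $S^2$ with two fibres of multiplicity two and Euler number $-1+\frac12+\frac12=0$.

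This Seifert space is the mapping torus of a half-turn of $S^2$, fibred by its flow lines. Take the cap to be the mapping torus of the half-turn of $B^3$, and take $\kappa$ to be the flow line through a point of the equator. An equatorial diameter then sweeps out a Möbius band with boundary $\kappa$. The cap is a disc bundle over this band, and the part lying over $\kappa$ is a tubular neighbourhood of $\kappa$ in the boundary. Adding the 2-handle therefore makes $Q'$ a disc bundle over $\mathbb{RP}^2$ with orientable total space.

Such a bundle is determined by the absolute value of its twisted Euler number $d$. The fundamental group of its boundary has order $4|d|$, and is infinite if $d=0$. Since $\pi_1(\partial Q')=\pi_1(\partial A_3)=\mathbb Z_4$, we have $|d|=1$. Thus $Q'$ is the cotangent disc bundle $Q$. ∎

### 3.2. Tubes and circle sums

Let $B_L\subset\mathbb R^3$ be the open ball of radius $L$, and let $S^1_\ell$ be the circle of length $\ell$. An *$(L,\ell)$-tube* is an open set isometric to $B_L\times S^1_\ell$. Its *core* is $\{0\}\times S^1_\ell$. In a simply connected spin manifold, a tube is *periodic* if a parallel frame along its core lifts to a closed loop in the spin bundle.

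**Definition.** We write $M\in\mathcal T(v)$ if, for all $\eta,L>0$ and all sufficiently small $\ell>0$, there is a metric on $M$ such that

* $\|r\|\le1+\eta$ and $\mathrm{vol}\le v+\eta$;
* there is an $(L,\ell)$-tube with null-homotopic core.

We write $M\in\mathcal T^s(v)$ if, in addition, $M$ is simply connected and spin and the tube can be chosen periodic.

Multiplying the metric by $1+\eta$ shows that

$$M\in\mathcal T(v)\ \Longrightarrow\ \mathrm{Vol}_{|r|}(M)\le v.\tag{2}$$

A null-homotopic embedded circle in a four-manifold is isotopic to a standard circle in a ball. Uniqueness of tubular neighbourhoods then gives the following fact [GS, §5.2].

> **(F)** The complement of a tubular neighbourhood of a null-homotopic circle in $M$ is diffeomorphic to $M\#(D^2\times S^2)$. On the boundary, the diffeomorphism can be taken to be an isomorphism of $S^2$-bundles over the circle.

Fix a metric on $S^2\times[0,1]$ that is isometric, near each boundary component, to a collar of the boundary in the closed Euclidean unit ball. Scale lengths by a constant $\Lambda$ large enough that $\|r\|\le1$. Call this Riemannian 3-manifold $P$.

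Suppose two Riemannian four-manifolds have $\|r\|\le1+\eta$ and contain $(\Lambda+3L,\ell)$-tubes. Remove $B_\Lambda\times S^1_\ell$ from each, and insert the product $P\times S^1_\ell$, respecting orientations. We call the result the *circle sum*. Its metric is smooth and has three properties.

* It satisfies $\|r\|\le1+\eta$.
* Its volume is at most the sum of the two volumes plus $\ell\,\mathrm{vol}(P)$.
* What remains of each original tube contains a parallel $(L,\ell)$-tube.

**Lemma 4.**

(a) *Suppose $M_i\in\mathcal T(v_i)$ for $i=1,2$, and $M_1$ has $\mathbb{CP}_2$ or $\overline{\mathbb{CP}}_2$ as a connected summand. Then $M_1\#M_2\#M_{1,1}\in\mathcal T(v_1+v_2)$.*

(b) *If $M_i\in\mathcal T^s(v_i)$ for $i=1,2$, then $M_1\#M_2\#(S^2\times S^2)\in\mathcal T^s(v_1+v_2)$.*

*Proof.* Choose tubes with the same small $\ell$ and form the circle sum. The metric conditions follow from the three properties above. The surviving tubes have null-homotopic cores, because deleting a circle does not change the fundamental group.

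By (F), the circle sum is $M_1\#M_2\#S$, where $S$ is an $S^2$-bundle over $S^2$. Thus $S$ is $S^2\times S^2$ or $M_{1,1}$. These two become diffeomorphic after connected sum with $\mathbb{CP}_2$ or $\overline{\mathbb{CP}}_2$, which proves (a).

In (b), both spin structures are periodic on the boundaries $S^2\times S^1$, so they extend across $P\times S^1$. The sum is therefore spin, so $S=S^2\times S^2$. The surviving tubes are periodic. ∎

## 4. Blocks of volume zero

**Proposition 5.** *The manifolds $M_{1,1}$ and $M_{0,k}$ for $0\le k\le4$ belong to $\mathcal T(0)$. The manifolds $S^4$ and $K3$ belong to $\mathcal T^s(0)$.*

*Proof.* It suffices to construct, for all small $\epsilon>0$, metrics with uniformly bounded Ricci curvature, volume tending to zero, and an $(L_0,c\epsilon)$-tube, where $L_0,c>0$ are fixed. Multiplying such a family by a large constant gives the required metrics. By Lemma 2, it also suffices to construct the family on an orbifold of which the manifold is a desingularization, with the tube away from the singular points.

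**The manifolds $S^4$, $M_{0,1}$ and $M_{1,1}$.** Let $I=(0,10)$, and let $\rho$ be the distance in $I$ to the nearer endpoint. Consider the Hopf circle bundle $I\times S^3\to I\times S^2$. Choose a metric $h$ on the base and a connection form $\theta$, with integral $2\pi$ on each fibre, such that:

* where $\rho\le3$, we have $h=d\rho^2+\rho^2g_{S^2}$ and $\theta$ is the Hopf connection;
* over some small ball $B$ in the region $\rho>3$, both $h$ and $\theta$ are flat.

The metric $h+\epsilon^2\theta^2$ has a tube of length $2\pi\epsilon$ over $B$.

To close the two ends, put $\nu=\epsilon/4$ and use the Ricci-flat metrics

$$F^{-1}d\rho^2+(\rho^2-\nu^2)g_{S^2}+\epsilon^2F\,\theta^2,\qquad F=\frac{\rho^2-2\mu\rho+\nu^2}{\rho^2-\nu^2}.\tag{3}$$

For $\mu=\nu$ and $\rho\ge\nu$, this is the Taub–NUT metric [Ha]. It closes smoothly by collapsing $S^3$ to a point. For $\mu=5\nu/4$ and $\rho\ge2\nu$, it is Page's Taub-bolt metric [Pa]. It closes smoothly by collapsing the Hopf fibres.

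At each end, use one of these two metrics for $\rho\le1$. On $1\le\rho\le2$, interpolate to $h+\epsilon^2\theta^2$ with a fixed cutoff function of $\rho$. With zero, one or two Taub-bolt ends, the closed manifold is respectively $S^4$, $\overline{\mathbb{CP}}_2$ (for a suitable orientation) or $M_{1,1}$. Its volume is $O(\epsilon)$.

The Ricci tensor vanishes for $\rho\le1$. Over the compact region $\rho\ge1$, the metric has the form $h_\epsilon+\epsilon^2f_\epsilon^2\theta^2$, where $h_\epsilon\to h$ and $f_\epsilon\to1$ smoothly. Locally write $\theta=dt+\alpha$ and set $w=\epsilon t$. The metric becomes

$$h_\epsilon+f_\epsilon^2(dw+\epsilon\alpha)^2,$$

whose coefficients converge smoothly to those of $h+dw^2$. So its curvature is uniformly bounded on this region.

The tube in $S^4$ is periodic. Indeed, a parallel frame along its core is invariant under the Hopf action. In $S^4\setminus\{\text{pole}\}\cong\mathbb C^2$, it therefore differs from a constant frame by the loop $\mathrm{diag}(e^{it},e^{it})$. This loop is trivial in $\pi_1(SO(4))=\mathbb Z_2$.

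**The manifolds $M_{0,2}$ and $M_{0,3}$.** The metrics just constructed on $S^4$ are invariant under the Hopf action. They descend to $S^4/\mathbb Z_2$ and $S^4/\mathbb Z_4$, with tubes of length $\pi\epsilon$ and $\pi\epsilon/2$. Now apply Lemma 3.

**The manifold $M_{0,4}$.** By the proof of [L1, Lemma 10.5], this is a desingularization of $(S^3\times S^1)/\mathbb Z_2$. Here the involution is conjugation on both factors of $S^3\times S^1\subset\mathbb H\times\mathbb C$. Choose an invariant metric on $S^3$ containing a closed flat ball disjoint from its image, and take its product with $S^1_\epsilon$.

**The manifold $K3$.** The Kummer surface is a desingularization of the flat orbifold $(T^3\times S^1_\epsilon)/\pm1$. A closed ball in $T^3$ disjoint from its negative gives a tube.

Choose a parallel complex structure on the four-torus. A parallel holomorphic volume form extends without zeros to the Kummer surface, and the resulting $SL(2,\mathbb C)$-structure induces the spin structure. A parallel frame along the core can be chosen within this $SL(2,\mathbb C)$-structure, so it lifts to a closed loop. Thus the tube is periodic. ∎

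## 5. Blocks of positive volume

The product $H^2\times S^2$ of the hyperbolic plane and the unit sphere has $s=0$, $W_\pm=0$ and Ricci eigenvalues $\pm1$. It is therefore a local model for equality in Lemma 1.

**Proposition 6.**

(a) *For $k\ge5$, we have $M_{0,k}\in\mathcal T\big(2\pi^2(k-4)\big)$.*

(b) *For $m\ge2$, we have $mK3\in\mathcal T^s\big(8\pi^2(m-1)\big)$.*

*Proof.* Fix $0<\eta\le1$ and $L\ge1$.

**Step 1: a finite-volume orbifold.** Let $\Sigma=H^2/\Gamma$ be a finite-area hyperbolic orbifold of genus zero, with $a$ cone points of order $2$, $b$ cone points of order $4$, and $c\ge1$ cusps. It exists whenever

$$\chi^{\rm orb}(\Sigma)=2-c-\frac a2-\frac{3b}4<0.$$

The group $\Gamma$ is the free product of the cyclic groups of the cone points and a free group of rank $c-1$.

Let $\mathbb Z_4\subset SO(3)$ be a group of rotations about a fixed axis. Define $\Gamma\to\mathbb Z_4$ by sending the rotation through $2\pi/q$ at a cone point of order $q$ to the rotation through $2\pi/q$, and sending the free generators to the identity. The orbifold

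$$X^\circ=(H^2\times S^2)/\Gamma$$

has two isolated singular points over each cone point, of the types allowed in §3.1. It has $\|r\|=1$ and volume $8\pi^2|\chi^{\rm orb}(\Sigma)|$.

**Step 2: making the cusps cylindrical.** Each end of $X^\circ$ is the quotient of $[0,\infty)\times\mathbb R\times S^2$, with metric

$$dt^2+f(t)^2dx^2+g_{S^2},\qquad f(t)=\lambda e^{-t},$$

by $(t,x,y)\mapsto(t,x+1,Ry)$. Here $R\in\mathbb Z_4$; let $d$ be its order.

Fix a smooth $u:\mathbb R\to[-1,0]$ with $0\le u'\le\eta$, equal to $-1$ for $t\le0$ and to $0$ for $t\ge t_0$. For $T>0$, replace $f$ by

$$f_T(t)=\lambda\exp\int_0^tu(\xi-T)\,d\xi .$$

This changes nothing for $t\le T$. The Gauss curvature of $dt^2+f_T^2dx^2$ is $-(u'+u^2)$, which lies in $[-1-\eta,0]$. So $\|r\|\le1+\eta$.

For $t\ge T+t_0$, the function $f_T$ equals the constant $\lambda'e^{-T}$, where $\lambda'$ does not depend on $T$. Given any small $\ell$, choose $T$ so that this constant is $\ell/d$. Cut the end off at $t=T+t_0+1$. The modified part has volume $O(\ell)$, with a constant depending on $\eta$.

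**Step 3: capping.** Let $D$ be a closed 3-ball with a metric $d\sigma^2+\phi(\sigma)^2g_{S^2}$ such that

* $\phi(\sigma)=\sigma$ for $\sigma\le3L$;
* $\phi\ge1$, $|\phi'|\le1$ and $|\phi''|\le\eta$ for $\sigma\ge3L$;
* $\phi=1$ near $\partial D$.

To obtain $\phi$, let $\phi'$ decrease slowly from $1$ to a small negative value, hold it there, and let it return slowly to $0$ as $\phi$ reaches $1$. The Ricci eigenvalues of $D$ are

$$-\frac{2\phi''}{\phi}\qquad\text{and}\qquad\frac{1-\phi'^2}{\phi^2}-\frac{\phi''}{\phi},$$

so $\|r\|\le1+\eta$.

Cap each end with the mapping torus $(\mathbb R\times D)/\mathbb Z$ of $R$, with metric $(\ell/d)^2dx^2+g_D$. The metrics match smoothly, and the cap has volume $O(\ell)$.

In the flat part of $D$, take a ball of radius $L$ centred in the equatorial plane at distance $2L$ from the origin. Its four images under $\mathbb Z_4$ are disjoint, so it sweeps out an $(L,\ell)$-tube. We have obtained a compact orbifold $X$ containing such a tube, with

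$$\|r\|\le1+\eta,\qquad \mathrm{vol}\le8\pi^2|\chi^{\rm orb}(\Sigma)|+O(\ell).$$

**Step 4: proof of (a).** Take $c=1$ and write $k=2a+3b$ with $a,b\ge0$. Then $\chi^{\rm orb}=1-k/4$, so the limiting volume is $2\pi^2(k-4)$. By Lemma 2, it remains to show that $M_{0,k}$ is a desingularization of $X$.

Over a small disc about a cone point of order $q$, the orbifold $X$ is $U_q=(D^2\times S^2)/\mathbb Z_q$. The decomposition

$$S^4=\partial(D^2\times B^3)=(D^2\times S^2)\cup(S^1\times B^3)$$

is $\mathbb Z_q$-invariant. It exhibits $U_q$ as the complement in $S^4/\mathbb Z_q$ of a tubular neighbourhood of a circle in the regular part.

Put $N_2=2\overline{\mathbb{CP}}_2$ and $N_4=3\overline{\mathbb{CP}}_2$. By Lemma 3 and (F), $U_q$ has a desingularization $N_q\#(D^2\times S^2)$, compatible with the orientation of $X$ and with the $S^2$-bundle structure of the boundary. Hence $X$ has a desingularization

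$$aN_2\#bN_4\#X_0,$$

where $X_0$ is an $S^2$-bundle over a disc, capped with $S^1\times B^3$ by a bundle map. Thus $X_0=S^4$, and the desingularization is $M_{0,k}$.

**Step 5: proof of (b).** Take $a=b=0$ and $c=m+1$. The limiting volume is $8\pi^2(m-1)$. Now $X$ is a manifold, and each cap is a product $S^1_\ell\times D$. The central flat ball of $D$, which we may take as large as we like, gives a tube around the core of the cap.

In $m$ of the caps, use this central tube to form the circle sum with a copy of $K3\in\mathcal T^s(0)$. By (F), this replaces each of those caps by $K3\#(D^2\times S^2)$, attached by a bundle map. As in Step 4, the result is $mK3\#S^4$.

A tube survives in each $K3$ piece. It remains periodic, because that piece is simply connected and so has only one spin structure. ∎

## 6. Proofs of Theorems A and B

*Proof of Theorem A.* By (2) and Lemma 1, it suffices to prove that

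$$M\in\mathcal T\big(2\pi^2\delta(M)\big)\quad\text{for every standard }M.\tag{4}$$

This statement does not depend on the orientation. The following five cases cover all standard manifolds.

* **$M_{j,k}$ with $j<k\le5j+4$.** Write $k-j=k_0+\dots+k_j$ with $0\le k_i\le4$ and $k_0\ge1$. Start from $M_{0,k_0}$ and add $M_{0,k_1},\dots,M_{0,k_j}$ using Lemma 4(a). Each of the $j$ sums contributes a copy of $M_{1,1}$. By Proposition 5, $M_{j,k}\in\mathcal T(0)$.
* **$M_{j,j}$ with $j\ge1$.** Start from $M_{1,1}$ and add $j-1$ copies of $S^4$ using Lemma 4(a). This gives $M_{j,j}\in\mathcal T(0)$.
* **$M_{j,k}$ with $k\ge5j+5$.** Start from $M_{0,k-5j}$, given by Proposition 6(a), and add $j$ copies of $M_{0,4}$ using Lemma 4(a). This gives $M_{j,k}\in\mathcal T(2\pi^2(k-5j-4))$.
* **$K_{m,n}$ with $n\ge m-1$.** Combine $m$ copies of $K3$ and $n+1-m$ copies of $S^4$ using Lemma 4(b). There are $n$ sums, so $K_{m,n}\in\mathcal T^s(0)$.
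* **$K_{m,n}$ with $n\le m-2$.** Start from $(m-n)K3$, given by Proposition 6(b), and add $n$ copies of $K3$ using Lemma 4(b). This gives $K_{m,n}\in\mathcal T^s(8\pi^2(m-n-1))$.

In each case the volume is $2\pi^2\delta(M)$. ∎

*Proof of Theorem B.* Part 2 follows from Theorem A and Lemma 1. If $2\chi+3\tau\le0$, the same two results show that every optimal metric is SFASD. Conversely, SFASD metrics are optimal.

A standard manifold is determined by its intersection form. So the results of [L1, Prop. 3.5] and [LM, Thm. A] quoted in §1 show that the standard manifolds with SFASD metrics are exactly those listed in part 1. ∎

Einstein metrics and half conformally flat metrics are Bach-flat. Hence every optimal metric on a standard manifold is Bach-flat.

## 7. Arbitrary fundamental groups

**Lemma 7.** *For each finitely presented group $G$, there is an inessential manifold $Z\in\mathcal T(0)$ with $\pi_1Z=G$ and $(2\chi+3\tau)(Z)=0$ that has $\overline{\mathbb{CP}}_2$ as a connected summand.*

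*Proof.* Let $Y$ be a connected sum of copies of $S^1\times S^2$, one for each generator of $G$. Represent the relators by disjoint knots $\gamma_1,\dots,\gamma_p\subset Y$.

Fix a metric $g_\Delta$ on a disc $\Delta$ that is flat near the centre and cylindrical near the boundary. Choose a metric $h$ on $Y$ for which the knots have disjoint neighbourhoods

$$(\Delta\times\mathbb R/\mathbb Z,\ g_\Delta+dy^2),$$

with $h$ cylindrical on both sides of each boundary torus. Arrange also that $h$ has a flat ball disjoint from these neighbourhoods.

Let $x\in\mathbb R/\mathbb Z$ be the coordinate on the second factor of $Y\times S^1$. Use the metric $h+\epsilon^2dx^2$ outside the sets $\Delta\times T^2$, and the metric $g_\Delta+\epsilon^2dy^2+dx^2$ inside them. Join the two across inserted necks $[0,2T]\times T^3$ with metric

$$dt^2+d\vartheta^2+f(t)^2dy^2+f(2T-t)^2dx^2 .$$

Here $\vartheta$ is arclength on $\partial\Delta$ and $T=|\log\epsilon|+2$. The function $\log f$ is obtained by smoothing $\max\{\log\epsilon,\min\{0,1-t\}\}$ with a fixed mollifier supported in $(-\frac12,\frac12)$.

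Then $f=1$ near $0$, $f=\epsilon$ for $t\ge T$, and $f\le Ce^{-t}$ on $[0,T]$. The ratios $f'/f$ and $f''/f$ are bounded independently of $\epsilon$. So the resulting metric on $Y\times S^1$ has bounded sectional curvature and volume $O(\epsilon)$.

For a fixed $L_0>0$, this metric contains $p+1$ disjoint $(L_0,\epsilon)$-tubes. Their cores are isotopic to $\gamma_1,\dots,\gamma_p$ and to $\gamma_0=\{\mathrm{pt}\}\times S^1$.

Rescale by a large constant, and along each tube form the circle sum with the copy of $M_{0,4}$ from Proposition 5. The framed isotopy classes of all the cores are independent of the parameters, so we always obtain the same manifold $Z$. By (F),

$$Z=Z'\#4(p+1)\overline{\mathbb{CP}}_2,$$

where $Z'$ is obtained from $Y\times S^1$ by surgery on $\gamma_0,\dots,\gamma_p$. Thus

$$\pi_1Z=G,\qquad\chi(Z)=6(p+1),\qquad\tau(Z)=-4(p+1).$$

A tube with null-homotopic core survives in each $M_{0,4}$ piece, so $Z\in\mathcal T(0)$.

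Finally, the trace of the surgeries has fundamental group $G$, so it is a bordism over $BG$ from $Y\times S^1$ to $Z'$. The map $Y\times S^1\to BG$ kills the circle factor, and hence factors up to homotopy through the 3-manifold $Y$. Therefore $Z'$ and $Z$ are inessential. ∎

We use Kreck's stable classification [Kr] in the following form. Suppose two closed oriented four-manifolds have fundamental group $G$, non-spin universal covers, equal signatures, and equal images of their fundamental classes in $H_4(G;\mathbb Z)$. Then they become orientedly diffeomorphic after adding suitable numbers of copies of $S^2\times S^2$ to each.

*Proof of Theorem C.* Let $Z$ be given by Lemma 7 for $G=\pi_1N$. Add copies of $\mathbb{CP}_2$ and $\overline{\mathbb{CP}}_2$ to both $N$ and $Z$ so that their signatures agree. Kreck's theorem then gives positive integers $a,b,a',b'$ with

$$N\#M_{a,b}\cong Z\#M_{a',b'}.$$

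For $j\ge a$ and $k\ge b$, it follows that

$$M=N\#M_{j,k}\cong Z\#M'\#M_{1,1},\qquad M'=M_{j-a+a'-1,\;k-b+b'-1}.$$

By (4) and Lemma 4(a), $\mathrm{Vol}_{|r|}(M)\le2\pi^2\delta(M')$.

Suppose first that $\tau(M)\le0$. We have $\chi(M)=\chi(Z)+\chi(M')$ and $\tau(M)=\tau(Z)+\tau(M')$. Hence

$$(2\chi+3\tau)(M')=(2\chi+3\tau)(M),\qquad (2\chi-3\tau)(M')\ge2\chi(M)-(2\chi-3\tau)(Z).$$

The last expression is nonnegative once $j+k$ is large. Then $\delta(M')=\delta(M)$, and Lemma 1 gives (1). The same argument applied to $\overline N$ handles $\tau(M)\ge0$. Choose $n_0\ge4$ large enough for both cases.

If $2\chi>3|\tau|$, every optimal metric is Einstein by Lemma 1. If $2\chi\le3|\tau|$, an optimal metric would be SFASD for one of the two orientations. Self-dual harmonic 2-forms on a compact SFASD manifold are parallel [L1, Prop. 3.4], so that orientation would have $b_+\le3$. This contradicts $b_\pm(M)\ge n_0\ge4$. ∎

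## References

[An] M. T. Anderson, *Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem*, Duke Math. J. 68 (1992).

[BL] K. Broder and R. A. Lafuente, *$T^2$-invariant Einstein metrics on closed 4-manifolds*, arXiv:2610.18219.

[Bo] F. Bonahon, *Difféotopies des espaces lenticulaires*, Topology 22 (1983).

[CG] J. Cheeger and M. Gromov, *Collapsing Riemannian manifolds while keeping their curvature bounded I*, J. Differential Geom. 23 (1986).

[CS] A. C.-P. Chu and D. Stern, *A variational construction for Einstein metrics on connected sums of $S^2\times S^2$*, arXiv:2610.29882.

[EH] T. Eguchi and A. J. Hanson, *Self-dual solutions to Euclidean gravity*, Ann. Physics 120 (1979).

[Fo] L. Foscolo, *ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface*, J. Differential Geom. 112 (2019).

[GH] G. W. Gibbons and S. W. Hawking, *Gravitational multi-instantons*, Phys. Lett. B 78 (1978).

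[Gr] M. Gromov, *Volume and bounded cohomology*, Publ. Math. IHÉS 56 (1982).

[GS] R. E. Gompf and A. I. Stipsicz, *4-Manifolds and Kirby Calculus*, Amer. Math. Soc., 1999.

[Ha] S. W. Hawking, *Gravitational instantons*, Phys. Lett. A 60 (1977).

[KLP] J. Kim, C. LeBrun and M. Pontecorvo, *Scalar-flat Kähler surfaces of all genera*, J. Reine Angew. Math. 486 (1997).

[Kr] M. Kreck, *Surgery and duality*, Ann. of Math. 149 (1999).

[L1] C. LeBrun, *Curvature functionals, optimal metrics, and the differential topology of 4-manifolds*, arXiv:math/0404251.

[L2] C. LeBrun, *Kodaira dimension and the Yamabe problem*, Comm. Anal. Geom. 7 (1999).

[L3] C. LeBrun, *Ricci curvature, minimal volumes, and Seiberg–Witten theory*, Invent. Math. 145 (2001).

[LM] C. LeBrun and B. Maskit, *On optimal 4-dimensional metrics*, J. Geom. Anal. 18 (2008); arXiv:0711.1668.

[LP] F. Laudenbach and V. Poénaru, *A note on 4-dimensional handlebodies*, Bull. Soc. Math. France 100 (1972).

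[LS] M. Li and S. Sun, *Compact toric Einstein four-manifolds*, arXiv:2610.10425.

[Oz] T. Ozuch, *Positive Einstein metrics on infinitely many four-manifolds*, arXiv:2610.08052.

[Pa] D. N. Page, *Taub-NUT instanton with an horizon*, Phys. Lett. B 78 (1978).

[RS] Y. Rollin and M. Singer, *Non-minimal scalar-flat Kähler surfaces and parabolic stability*, Invent. Math. 162 (2005).

[Su] I. Şuvaina, *ALE Ricci-flat Kähler metrics and deformations of quotient surface singularities*, Ann. Global Anal. Geom. 41 (2012).
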